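\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\Cs}{\mathscr C}
\newcommand{\Ham}{\mathrm H}
\newcommand{\K}{\mathrm K}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Ain}{A_{\mathrm{in}}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Landau damping on Anosov manifolds]{Landau damping on Anosov manifolds:\\ Coulomb interactions and slow particles}
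\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Vlasov equations on a closed manifold of dimension $n\geqslant2$ with Anosov geodesic flow, near homogeneous equilibria satisfying a Penrose condition. For the Vlasov--Poisson system, we prove exponential damping in finite regularity when the distribution is constant near the null section. For smooth kernels, we remove every condition on the support and obtain the optimal rate $t^{-n}$. For repulsive interactions, all nonincreasing equilibria satisfy the Penrose condition, whatever their size. This extends a theorem of Chaubet, Han-Kwan and Rivi\`ere on small data, smooth kernels and supports avoiding the null section.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected Riemannian manifold of dimension $n\geqslant 2$ whose geodesic flow is Anosov, for instance a manifold of negative curvature. On $M=\mathrm T^*\Sigma$ we set $r=|\xi|$ and $\Ham=r^2/2$. We denote by $X$ the geodesic vector field, by $\varphi_t$ its flow and by $\pi_*$ integration along the fibers. A potential $V$ on $\Sigma$ generates the vertical vector field $Y_V=-\nabla V\cdot\nabla_\xi$. We consider the Vlasov equation
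\begin{equation}\label{vlasov}
\partial_tu+Xu+Y_\Phi u=0,\qquad \Phi=\K\pi_*u,
\end{equation}
where $\K$ is a real linear operator such that
\begin{equation}\label{K}
\K1=0,\qquad \K:H^s(\Sigma)\to H^{s+2}(\Sigma)\ \text{ is bounded for every }s\in\R.
\end{equation}
This includes the Poisson interactions $\K=\pm\Delta^{-1}$, as well as smooth kernels with zero mean in the second variable.

By an \emph{equilibrium} we mean a function $\mu(\Ham)$, where $\mu\in\Cs^\infty([0,\infty))$ and $|\mu^{(j)}(h)|\leqslant C_je^{-ch}$ for some $c>0$ and all $j$. We write
$$
u=\mu(\Ham)+g,\qquad g_0=g|_{t=0},\qquad \sigma=\pi_*g-\frac1{\mathrm{vol}\,\Sigma}\int_\Sigma\pi_*g .
$$
Thus $\sigma$ is the fluctuation of the density, and $\Phi=\K\sigma$. The linear response of the equilibrium is
$$
\mathcal R(t)V=\pi_*\big[(\mu'(\Ham)XV)\circ\varphi_{-t}\big],\qquad \cK(t)=\mathcal R(t)\K .
$$
We shall see that $\cK$ is integrable on $\R_+$ as an operator on $H^{-1/2}(\Sigma)$.

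\begin{defi}
The equilibrium is \emph{Penrose stable} if $\Id-\int_0^\infty e^{-\lambda t}\cK(t)\,\dd t$ is injective on $H^{-1/2}(\Sigma)$ whenever $\operatorname{Re}\lambda\geqslant0$.
\end{defi}

The vacuum $\mu=0$ is Penrose stable for every $\K$. Our first result covers the Vlasov--Poisson system. Brackets denote integration against the Liouville measure.

\begin{theo}\label{thmA}
There are an even integer $N$ and $\vt_0>0$, depending only on $\Sigma$, with the following property. Let $\K$ satisfy \eqref{K} and let $0<r_0<1$. Let $\mu$ be Penrose stable, with $\mu'(\Ham)$ supported in $\Omega=\{r_0\leqslant r\leqslant r_0^{-1}\}$.

Then there are $C,\gamma,\eps_0>0$ such that, if $g_0$ is supported in $\Omega$ and $\eps=\|g_0\|_{\Cs^N}\leqslant\eps_0$, equation \eqref{vlasov} has a unique global classical solution with compact support in $\xi$. For $t\geqslant0$,
$$
\|\sigma(t)\|_{H^{-1/2}}\leqslant C\eps e^{-\gamma t},\qquad \|\sigma(t)\|_{H^{N/2}}\leqslant C\eps^{1/3}e^{-\gamma t}.
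$$
Moreover there is $h_\infty$ with $\|h_\infty-\mu\|_{L^\infty}\leqslant C\eps$ such that, for every $\phi\in\Cs^\infty_c(M)$,
$$
|\la u(t)-h_\infty(\Ham),\phi\ra|\leqslant C\eps e^{-\gamma t}\|\phi\|_{\Cs^N}.
$$
If $\mu=0$, one can take $\gamma=\vt_0r_0$.
\end{theo}

The second result allows particles of all speeds.

\begin{theo}\label{thmB}
Let $\K$ have a smooth kernel, with $\K1=0$, and let $\mu$ be Penrose stable. Set $\ell=3n+2$. There are $C,\eps_0>0$ such that, if
$$
\eps=\sum_{j\leqslant \ell}\sup_Me^{r}|\nabla^jg_0|\leqslant\eps_0,
$$
then \eqref{vlasov} has a unique global classical solution with $e^ru$ bounded on bounded time intervals. There is $h_\infty$ with $\|h_\infty-\mu\|_{L^\infty}\leqslant C\eps$ such that, for $t\geqslant 0$ and $\phi\in\Cs^\infty_c(M)$,
$$
\|\sigma(t)\|_{H^{-\ell}}\leqslant C\eps\la t\ra^{-n},\qquad
|\la u(t)-h_\infty(\Ham),\phi\ra|\leqslant C\eps\la t\ra^{-n}\|\phi\|_{\Cs^\ell}.
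$$
In particular $\|\Phi(t)\|_{\Cs^j}\leqslant C_j\eps\la t\ra^{-n}$ for every $j$.
\end{theo}

Both theorems apply to large equilibria, thanks to the next criterion.

\begin{prop}\label{penrose}
Assume that $\K$ satisfies \eqref{K} and is symmetric and nonnegative, for instance $\K=(-\Delta)^{-1}$. Then every nonincreasing $\mu$ is Penrose stable.
\end{prop}

Thus Theorem~\ref{thmA} applies to smoothed waterbags, and Theorem~\ref{thmB} to Maxwellians, of any mass. Negative times follow from the symmetry $\xi\mapsto-\xi$.

\begin{rema}
The exponent $n$ cannot be improved, even for $\K=0$. Let $\Sigma$ be hyperbolic, with a Laplace eigenfunction $\psi$ whose eigenvalue lies in $(0,(n-1)^2/4)$. Such manifolds exist in every dimension: take large cyclic covers of those in \cite{Mi}. The mean of $\psi$ over spheres of radius $\tau$ is $s(\tau)\psi$, where the spherical function $s$ is positive. Take $g_0=\eps a(r)\psi(x)$, with $a\geqslant0$ a cutoff equal to $1$ near $0$. Then
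$\int_\Sigma\sigma(t)\psi=c\eps\int_0^\infty a(r)s(rt)r^{n-1}\dd r\geqslant c'\eps\la t\ra^{-n}$.
\end{rema}

\subsection{Earlier work on Anosov manifolds}
For $\K=0$, convergence to equilibrium follows from the exponential mixing theorems of Dolgopyat \cite{Do} and Liverani \cite{Li}. Weak mean-field couplings of Anosov diffeomorphisms were studied in \cite{BLS}.

To our knowledge, the only earlier result on nonlinear damping for \eqref{vlasov} in this geometry is due to Chaubet, Han-Kwan and Rivi\`ere \cite{CHR}. It is the case of Theorem~\ref{thmA} in which $\mu=0$ and $\K$ has a smooth kernel. Those authors single out three open problems: the Poisson interaction, data meeting the null section, and nonzero equilibria. The statements above address each of them.

We take from \cite{CHR} the scheme of a bootstrap resting on a bilinear estimate in anisotropic norms. Their norms are built from the escape functions of \cite{FS} and rely on the resolvent bounds of \cite{NZ}. Ours only involve cones, in the manner of Baladi and Tsujii \cite{BT} and of radial estimates \cite[Appendix E]{DZ}, and we use mixing as a black box.

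\subsection{Comparison with flat geometries}
On the torus, nonlinear Landau damping for Vlasov--Poisson holds in analytic and Gevrey classes \cite{MV,BMM1}. Plasma echoes obstruct this scenario in Sobolev spaces \cite{Be}. Theorem~\ref{thmA} shows that finite regularity is enough on Anosov manifolds. For the HMF model on the circle, finite regularity was reached in \cite{FR} by combining a decaying low norm with a growing high norm, and we follow that pattern. Equilibria which are constant near a degenerate point of the free dynamics also appear in \cite{FRS}.

Theorem~\ref{thmB} is closer to the results for screened interactions on $\R^n$, where the density also decays like $t^{-n}$; see \cite{BMM2,HNR} for $n\geqslant3$ and \cite{HNX} for $n=2$. Our use of a Volterra equation and of its resolvent comes from \cite{MV,HNR}.

\subsection{What remains open}
We do not prove the natural common generalization of the two theorems, namely damping for Vlasov--Poisson with no condition on the support. For singular $\K$ we bound $\|\sigma(t)\|_{H^N}$ only by $\la t\ra^p$, with $p$ depending on $N$. This can be interpolated against exponential decay, but not against the rate $t^{-n}$.

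\subsection{Organization of the article}
Section~\ref{s:outline} is an informal outline. Section~\ref{s:cones} introduces the norms and proves the bilinear estimate. Section~\ref{s:shell} treats transport by a given small potential at speeds of order one. Section~\ref{s:linear} deals with the linearized equation and Proposition~\ref{penrose}. Theorems~\ref{thmA} and~\ref{thmB} are proved in Sections~\ref{s:A} and~\ref{s:B}.

\section{An outline of the argument}\label{s:outline}

The perturbation solves
\begin{equation}\label{g}
\partial_tg+(X+Y_\Phi)g=F,\qquad F=\mu'(\Ham)X\Phi .
\end{equation}
We cut $g$ into pieces living at speeds $r\approx2^{-j}$ and rescale each piece to unit speed. A piece remains smooth in a cone of codirections, and this suffices to run Duhamel's formula against the free flow. Its density is then the sum of the linear response of its radial average and of a \emph{superlinear} remainder.

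For the Poisson interaction, the estimate of this remainder loses derivatives. We recover them by interpolation with a high norm of the density. That norm grows only polynomially, because the evolved fibers remain graphs over $\Sigma$ and because velocity averaging gains regularity.

Near the null section, a particle of speed $r$ only starts to feel the hyperbolicity at time $1/r$. Before that time we use another expanding mechanism, the dilation of the fibers in the variable $t\xi$. A piece of speed $r$ then responds to the potential with strength $r^{n-2}$, which is summable over dyadic $r\leqslant 1$ if $n\geqslant3$. For $n=2$ the sum diverges logarithmically. However, in dimension two the response of each piece to a \emph{static} potential vanishes. We exploit this by propagating H\"older regularity in time.

\section{Cones and anisotropic norms}\label{s:cones}

After fixing notation, we prove a composition estimate. We then deduce the propagation of regularity in cones and the bilinear estimate.

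\subsection{Geometric setting and notation}
Let $M_1=\{r=1\}$. In polar coordinates, $X=rX_1$ and the Liouville measure is $r^{n-1}\dd r\,\dd\mathrm L_1$. The dilations $D_a(x,\xi)=(x,a\xi)$ satisfy $\varphi_tD_a=D_a\varphi_{at}$. We write $\bar w(r)$ for the average of $w$ over $\{|\xi|=r\}$, and call $w$ \emph{centered} if $\bar w=0$. We set $\phi_\tau=\phi\circ\varphi_\tau$. Functions on $\Sigma$ are viewed as functions on $M$. Note that $Y_Vb=-b'(r)X_1V$ for radial $b$, and that $X_1V$ is odd in $\xi$, hence centered.

The letter $\vt$ denotes a positive constant depending only on $\Sigma$, which we decrease finitely many times. We use two classical facts.

First, by \cite{Li}, if $a$ or $b$ has zero mean on $M_1$, then
\begin{equation}\label{mixing}
\Big|\int_{M_1}a\,(b\circ\varphi_t)\,\dd\mathrm L_1\Big|\leqslant Ce^{-\vt|t|}\|a\|_{H^{1/4}}\|b\|_{H^{1/4}}.
\end{equation}
The cited theorem gives this with $\Cs^1$ norms. Sobolev embedding and interpolation with the trivial $L^2$ bound give \eqref{mixing}.

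Second, the stable and unstable bundles $E^s,E^u$ meet the vertical bundle trivially. They are the graphs of continuous symmetric endomorphisms $U^s,U^u$ of $\xi^\perp$ solving the Riccati equation $XU+U^2+R_\xi=0$, where $R_\xi=R(\cdot,\xi)\xi$. See \cite{Kl,Eb,Pa}.

Let $E^c=\R X\oplus\R\partial_r$. Let $E_s^*,E_u^*,E_c^*$ be the annihilators of $E^s\oplus E^c$, $E^u\oplus E^c$ and $E^s\oplus E^u$. We split covectors on $\{r>0\}$ as $\zeta=\zeta_s+\zeta_c+\zeta_u$, and note that $\dd r\in E_c^*$. For a diffeomorphism $f$, put $\tilde f(z,\zeta)=(f(z),\dd f(z)^{-\top}\zeta)$. Over compact subsets of $\{r>0\}$, there is $c>0$ such that, for $t\geqslant0$,
\begin{equation}\label{anosov}
|\tilde\varphi_t\zeta_s|\leqslant Ce^{-ct}|\zeta_s|,\qquad |\tilde\varphi_{-t}\zeta_u|\leqslant Ce^{-ct}|\zeta_u|,\qquad|\tilde\varphi_{\pm t}\zeta_c|\leqslant C\la t\ra|\zeta_c|.
\end{equation}
We also write $\zeta_h,\zeta_v$ for the horizontal and vertical components of $\zeta$. Since $E^s\oplus\R X$ is transverse to the fibers,
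\begin{equation}\label{transv}
E_s^*\cap\{\zeta_v=0\}=\{0\}.
\end{equation}

\subsection{A composition estimate}
Set $m=2n$. The integer $k\geqslant m+2$ will be large and depend only on $n$. For a potential, $\|V\|$ stands for $\|V\|_{\Cs^k(\Sigma)}$.

A \emph{cutoff operator} is a pseudodifferential operator of order $0$ on $M$, with compactly supported kernel and principal symbol in $[0,1]$. We say that $A=1$ on a closed cone if $\WF(1-A)$ does not meet it. We set
$$
\|w\|_A=\|Aw\|_{H^m}+\|w\|_{L^2}.
$$
Everything below takes place in a compact part of $M$, which we embed in a closed manifold. We take $\|v\|_{H^m}=\|Lv\|_{L^2}$, with $L$ invertible of principal symbol $|\zeta|^m$ for a metric of our choice.

\begin{lemm}\label{comp}
Let $A,B$ be cutoff operators, $Q\subset M$ a compact set, $\Theta>0$ and $f_0$ a smooth diffeomorphism. Assume that, whenever $z\in Q$ and $(z,\zeta)\in\WF(A)$, the point $(z',\zeta')=\tilde f_0(z,\zeta)$ satisfies
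$$
(z',\zeta')\notin\WF(1-B),\qquad|\zeta|^m<\Theta\,|\det\dd f_0(z)|^{1/2}|\zeta'|^m .
$$
Then
$$
\|A(a\cdot w\circ f)\|_{H^m}\leqslant\Theta\|Bw\|_{H^m}+C\|w\|_{L^2}
$$
for all $f$ close enough to $f_0$ in $\Cs^{k-1}$ near $Q$, and all $a$ supported in $Q$ with $|a|\leqslant1$. The constant $C$ is uniform when $a$ is bounded in $\Cs^{k-1}$.
\end{lemm}

\begin{proof}
By compactness, the assumptions hold uniformly for $f$ near $f_0$, with some $\Theta'<\Theta$ in place of $\Theta$. By the first one, $Aaf^*(1-B)$ is bounded from $L^2$ to $H^m$. By the change of variables formula, $LAaf^*L^{-1}=Pf^*$, where $P$ has order $0$ and principal symbol bounded by $|\zeta|^m/|\zeta'|^m$. The operator $|\det\dd f|^{1/2}f^*$ is an isometry of $L^2$. The sharp $L^2$ bound for operators of order $0$ therefore gives
$$
\|Aaf^*v\|_{H^m}\leqslant\tfrac12(\Theta+\Theta')\|v\|_{H^m}+C\|v\|_{H^{m-1}}.
$$
Take $v=Bw$ and interpolate the last term between $H^m$ and $L^2$. Each of these steps of the calculus \cite[Appendix E]{DZ} involves a number of derivatives of $f$ and $a$ which depends only on $n$.
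\end{proof}

\subsection{Propagation of regularity in a shell}
Consider the shells
$$
\cS_0=\{\tfrac34\leqslant r\leqslant\tfrac92\},\qquad\cS=\{\tfrac12\leqslant r\leqslant5\},\qquad\cS'=\{\tfrac14\leqslant r\leqslant6\}
$$
and the cones
$$
\cC^s(\alpha)=\{|\zeta_c|+|\zeta_u|\leqslant\alpha|\zeta_s|\},\qquad\cC^{cs}(\alpha)=\{|\zeta_u|\leqslant\alpha(|\zeta_c|+|\zeta_s|)\}.
$$
Define $\cC^{cu}(\alpha)$ by exchanging $s$ and $u$ in $\cC^{cs}(\alpha)$. A cutoff operator is \emph{adapted} to $\cC(\alpha)$ if it equals $1$ on $\cC(\alpha)$ over $\cS'$ and has wavefront set in $\cC(2\alpha)$.

By \eqref{anosov}, there is $C_0\geqslant1$ such that $\tilde\varphi_{-t}\cC^s(\alpha)\subset\cC^s(C_0\alpha)$ over $\cS'$ for all $t\geqslant0$. By \eqref{transv}, we can fix $\alpha$ so small that
\begin{equation}\label{alpha}
\cC^s(4C_0^2\alpha)\cap\{\zeta_v=0\}=\{0\}\quad\text{over }\cS'.
\end{equation}
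Let $A_+$, $\Ain$, $A_0$, $A_-$ be adapted to $\cC^s(\alpha)$, $\cC^s(2C_0\alpha)$, $\cC^{cs}(1)$, $\cC^{cu}(1/\alpha)$ respectively. Then $\WF(1-A_+)$ and $\WF(1-A_-)$ are disjoint over $\cS'$.

\begin{prop}\label{propag}
Let $w$ solve
\begin{equation}\label{lin}
\partial_tw+(X+Y_{V(t)})w=F(t)\quad\text{on }[0,T],
\end{equation}
with $w(t),F(t)$ supported in $\cS$ and $\|V(t)\|\leqslant\delta$. If $\delta$ is small enough, then
\begin{equation}\label{narrow}
\|w(t)\|_{A_+}\leqslant C\Big(\|w(0)\|_{\Ain}+\int_0^t\|F\|_{\Cs^m}\Big).
\end{equation}
For every $\eta>0$, if $\delta$ is small enough in terms of $\eta$, then
\begin{equation}\label{wide}
\|w(t)\|_{A_0}\leqslant C_\eta e^{\eta t}\Big(\|w(0)\|_{H^m}+\int_0^t\|F\|_{\Cs^m}\Big).
\end{equation}
The constants are independent of $T$.
\end{prop}

\begin{proof}
Let $\Psi_{s,t}$ be the flow of $X+Y_V$ from time $t$ to time $s$. It preserves the volume, so $\|w(t)\|_{L^2}\leqslant\|w(0)\|_{L^2}+\int_0^t\|F\|_{L^2}$. If $a(r)$ is a cutoff supported in $\cS'$ and equal to $1$ on $\cS$, then
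$$
w(t+T_0)=a\cdot w(t)\circ\Psi_{t,t+T_0}+a\int_t^{t+T_0}F(s)\circ\Psi_{s,t+T_0}\,\dd s .
$$
For $T_0$ large, $\tilde\varphi_{-T_0}$ maps $\cC^s(2\alpha)$ into $\cC^s(\alpha)$ and more than doubles the norm there. For $\delta$ small, Lemma~\ref{comp} with $f_0=\varphi_{-T_0}$ gives
$$
\|A_+w(t+T_0)\|_{H^m}\leqslant\tfrac12\|A_+w(t)\|_{H^m}+C\|w(t)\|_{L^2}+C\int_t^{t+T_0}\|F\|_{\Cs^m}.
$$
For $t\in[0,T_0]$, the same lemma with $f_0=\varphi_{-t}$ and $B=\Ain$ gives \eqref{narrow}, uniformly in $t$ by compactness. Iteration gives \eqref{narrow} for all $t$.

Similarly, for $T_0$ large, $\tilde\varphi_{-T_0}$ maps $\cC^{cs}(2)$ into $\cC^{cs}(1)$, and $|\zeta|\leqslant CT_0|\tilde\varphi_{-T_0}\zeta|$ on that cone. Choose $T_0$ with $(CT_0)^m<e^{\eta T_0}$ and repeat the argument with $\Theta=e^{\eta T_0}$. This gives \eqref{wide}.
\end{proof}

\subsection{A bilinear estimate}
From now on, test functions paired with functions supported in $\cS_0$ are tacitly multiplied by a radial cutoff, supported in $\cS$ and equal to $1$ near $\cS_0$.

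\begin{prop}\label{bilinear}
If $w$ is supported in $\cS_0$, $\phi$ is centered and $\tau\geqslant0$, then
$$
|\la w,\phi_\tau\ra|\leqslant Ce^{-\vt\tau}\|w\|_{A_+}\|\phi\|_{\Cs^m},\qquad
|\la w,Y_V\phi_\tau\ra|\leqslant Ce^{-\vt\tau}\|V\|\,\|w\|_{A_+}\|\phi\|_{\Cs^m}.
$$
\end{prop}

\begin{proof}
Integrating \eqref{mixing} in $r$ gives $\|\phi_\tau\|_{H^{-1}}\lesssim e^{-\vt\tau}\|\phi\|_{\Cs^m}$. The time-reversed form of \eqref{wide}, with $V=F=0$ and the same proof, gives $\|A_-\phi_\tau\|_{H^2}\leqslant C_\eta e^{\eta\tau}\|\phi\|_{\Cs^m}$. Taking $\eta=\vt/4$ and interpolating, we get $\|A_-\phi_\tau\|_{H^1}\lesssim e^{-\vt\tau/6}\|\phi\|_{\Cs^m}$.

Let $P$ be $1$ or $Y_V$, multiplied by the radial cutoff. Then
$$
\la w,P\phi_\tau\ra=\la A_+w,P\phi_\tau\ra+\la(1-A_+)w,PA_-\phi_\tau\ra+\la(1-A_+)w,P(1-A_-)\phi_\tau\ra .
$$
Up to the factor $\|V\|$, the first two terms are bounded by $\|A_+w\|_{H^2}\|\phi_\tau\|_{H^{-1}}$ and $\|w\|_{L^2}\|A_-\phi_\tau\|_{H^1}$. The operator $(1-A_+)^*P(1-A_-)$ is smoothing, so the third is bounded by $\|w\|_{L^2}\|\phi_\tau\|_{H^{-1}}$.
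\end{proof}

\section{Transport by a small potential}\label{s:shell}

We now isolate the response of the radial average of a solution of \eqref{lin}, and show that the rest is superlinear. Other speeds reduce to unit speed by scaling. If $g$ solves \eqref{lin} with potential $\Phi$ and source $F$, then $g(t_*+t/a)\circ D_a$ solves it with
\begin{equation}\label{scaling}
\text{potential }\ a^{-2}\Phi(t_*+t/a)\qquad\text{and source }\ a^{-1}F(t_*+t/a)\circ D_a .
\end{equation}
Moreover $\la g,\phi\ra=a^n\la g\circ D_a,\phi\circ D_a\ra$.

\subsection{The superlinear remainder}
In this section $w$ is as in Proposition~\ref{propag}, $w(t)$ and $F(t)$ are supported in $\cS_0$, and $F(t)$ is centered. Let $\cN>0$ be any upper bound for $\|w(0)\|_{\Ain}+\int_0^T\|F\|_{\Cs^m}$. For centered $\phi$, Duhamel's formula reads
\begin{equation}\label{duhamel}
q(t):=\la w(t),\phi\ra-\int_0^t\la F(s),\phi_{t-s}\ra\,\dd s=\la w(0),\phi_t\ra+\int_0^t\la w(s),Y_{V(s)}\phi_{t-s}\ra\,\dd s .
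\end{equation}
Propositions~\ref{propag} and~\ref{bilinear} give
\begin{equation}\label{crude}
|q(t)|\leqslant C\|\phi\|_{\Cs^m}\Big(e^{-\vt t}\|w(0)\|_{\Ain}+\cN\int_0^te^{-\vt(t-s)}\|V(s)\|\,\dd s\Big).
\end{equation}
Since $\la w-\bar w,\phi\ra=\la w,\phi-\bar\phi\ra$, it follows that, for \emph{every} $\phi$,
\begin{equation}\label{weak}
\begin{gathered}
|\la w(t)-\bar w(t),\phi\ra|\leqslant C\cN\,\mathfrak e(t)\|\phi\|_{\Cs^m},\\
\mathfrak e(t)=e^{-\vt t}+\int_0^te^{-\vt(t-s)}\big(\|V(s)\|+\cN^{-1}\|F(s)\|_{\Cs^m}\big)\,\dd s .
\end{gathered}
\end{equation}
For radial $b$ supported in $\cS_0$ we have
\begin{equation}\label{cV}
\begin{gathered}
\la b,Y_V\phi_\tau\ra=\int b'(r)c_V(\tau,r)\,\dd r=-\int b(r)\partial_rc_V(\tau,r)\,\dd r,\\
c_V(\tau,r)=r^{n-1}\int_{M_1}X_1V(z)\,\phi(r,\varphi_{r\tau}z)\,\dd\mathrm L_1(z).
\end{gathered}
\end{equation}
Each derivative in $r$ replaces $\phi$ by $\partial_r\phi+\tau X_1\phi$. Hence \eqref{mixing} gives
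\begin{equation}\label{cVbound}
\|c_V(\tau,\cdot)\|_{\Cs^2}\leqslant Ce^{-\vt\tau}\|V\|\,\|\phi\|_{\Cs^3}.
\end{equation}
The response of the radial average is
$$
I(t)=\int_0^t\la\bar w(s),Y_{V(s)}\phi_{t-s}\ra\,\dd s .
$$

\begin{lemm}\label{super}
There is $\kappa\in(0,1/2)$, depending only on $\Sigma$, such that for centered $\phi$,
$$
|q(t)-\la w(0),\phi_t\ra-I(t)|\leqslant C\cN\|\phi\|_{\Cs^{m+1}}\int_0^te^{-\vt(t-s)/2}\|V(s)\|\,\mathfrak e(s)^\kappa\,\dd s .
$$
\end{lemm}

\begin{proof}
There is $\Lambda>0$ with $\|Y_V\phi_\tau\|_{\Cs^m}\lesssim e^{\Lambda\tau}\|V\|\|\phi\|_{\Cs^{m+1}}$. We bound $\la w(s)-\bar w(s),Y_V\phi_\tau\ra$ either by Proposition~\ref{bilinear} and \eqref{cVbound}, or by \eqref{weak}. This gives the bound
$$
C\cN\|V\|\|\phi\|_{\Cs^{m+1}}\min\big(e^{-\vt\tau},\,\mathfrak e(s)e^{\Lambda\tau}\big).
$$
With $\kappa=\vt/(2\vt+2\Lambda)$, the minimum is at most $\mathfrak e(s)^\kappa e^{-\vt\tau/2}$.
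\end{proof}

As $F$ is centered, the radial average evolves according to
\begin{equation}\label{mean}
\frac{\dd}{\dd t}\la w(t),b\ra=\la w(t),Y_{V(t)}b\ra\qquad(b\text{ radial}).
\end{equation}
The function $Y_Vb=-b'(r)X_1V$ is only singular in the codirection $\dd r$, where $A_0=1$. Therefore $\|(1-A_0)^*Y_Vb\|_{L^2}+\|Y_Vb\|_{H^{-2}}\lesssim\|V\|\|b\|_{H^{-1}}$, and by duality
\begin{equation}\label{meanH1}
\|\partial_t\bar w(t)\|_{H^1}\leqslant C\|V(t)\|\,\|w(t)\|_{A_0}.
\end{equation}

\subsection{A cancellation in dimension two}
For a function on $[0,T]$ with values in a normed space, set
\begin{equation}\label{bracket}
[V]=\sup_t\la t\ra^n\|V(t)\|+\mathbf 1_{n=2}\,\sup_{s<t}\,\la s\ra^{2+\kappa}\frac{\|V(t)-V(s)\|}{(t-s)^\kappa}.
\end{equation}
In the second supremum, pairs with $t-s\geqslant\la s\ra$ are controlled by the first one.

\begin{prop}\label{dim2}
Let $n=2$, and assume also that $\|F(t)\|_{\Cs^m}\leqslant\cN\la t\ra^{-2}$. Let $\psi$ be a function on $\Sigma$ with zero mean, and let $\phi$ be $\psi$ or $X\psi$. Then
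$$
|q(t)|\leqslant C\|\psi\|_{\Cs^{m+2}}\Big(\|w(0)\|_{\Ain}+\cN[V](1+[V])\Big)\la t\ra^{-2-\kappa}.
$$
\end{prop}

\begin{proof}
Assume $\|\psi\|_{\Cs^{m+2}}=1$. We have $\mathfrak e(s)\lesssim(1+[V])\la s\ra^{-2}$. By Lemma~\ref{super} and Proposition~\ref{bilinear}, it remains to estimate
$$
I(t)=-\int_0^t\!\!\int\bar w(s,r)\,\partial_rc_{V(s)}(t-s,r)\,\dd r\,\dd s .
$$
We replace $V(s)$ by $V(t)$, then $\bar w(s)$ by $\bar w(t)$, and we extend the integral to $s=-\infty$. By \eqref{cVbound} and \eqref{mean}, the total error is at most
$$
C\cN\Big(e^{-\vt t}\|V(t)\|+\int_0^te^{-\vt(t-s)}\Big(\|V(t)-V(s)\|+\|V(t)\|\int_s^t\|V\|\Big)\dd s\Big).
$$
This is $O\big(\cN[V](1+[V])\la t\ra^{-2-\kappa}\big)$.

It remains to see that the main term vanishes. Integrating by parts along the flow, and using that $\phi$ is centered, we find
$$
\int_0^\infty c_V(\tau,r)\,\dd\tau=r^{n-2}\int_{M_1}V\,\phi(r,\cdot)\,\dd\mathrm L_1 .
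$$
For $\phi=\psi$ this is independent of $r$, since $n=2$. For $\phi=X\psi$ it is zero by parity. In both cases its derivative in $r$ vanishes.
\end{proof}

\section{The linearized equation}\label{s:linear}

Both proofs will estimate $E=\sigma-\cK*\sigma$, where $*$ is convolution on $\R_+$. In this section we invert this relation and prove Proposition~\ref{penrose}.

\subsection{The resolvent kernel}
By \eqref{mixing},
\begin{equation}\label{Rbound}
\|\mathcal R(t)\|_{H^{3/2}\to H^{-1/4}}\leqslant C\int_0^\infty|\mu'(r^2/2)|\,r^ne^{-\vt rt}\,\dd r\leqslant C\la t\ra^{-n-1}.
\end{equation}
The map $t\mapsto\mathcal R(t)$ is continuous for this norm. Hence $\cK(t)$ is a continuous integrable family of compact operators on $H^{-1/2}$. The same holds on $H^{-\ell}$ if $\K$ has a smooth kernel.

\begin{lemm}\label{resolvent}
If $\mu$ is Penrose stable, then $\sigma=E+\cG*E$ for a kernel $\cG$ with the following properties.
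\begin{enumerate}
\item[(i)] Under the assumptions of Theorem~\ref{thmA}, $e^{\gamma t}\|\cG(t)\|_{H^{-1/2}\to H^{-1/2}}$ is integrable for some $\gamma>0$.
\item[(ii)] Under the assumptions of Theorem~\ref{thmB}, $\|\cG(t)\|_{H^{-\ell}\to H^{-\ell}}\lesssim\la t\ra^{-n-1}$. Consequently $[\sigma]\leqslant C[E]$ for the norm \eqref{bracket} with values in $H^{-\ell}$.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\widehat\cK$ be the Laplace transform. By the Fredholm alternative, $\Id-\widehat\cK(\lambda)$ is invertible for $\operatorname{Re}\lambda\geqslant0$. In case (ii) we use here that $\widehat\cK(\lambda)$ maps $H^{-\ell}$ into $H^{-1/2}$. We apply the operator-valued Paley--Wiener theorem \cite{Gr,Pr}: if $\cK\in L^1(\R_+)$ takes values in the bounded operators on a Banach space and $\Id-\widehat\cK$ is invertible on the closed right half-plane, then there is $\cG\in L^1(\R_+)$ with $\cG=\cK+\cK*\cG=\cK+\cG*\cK$.

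In case (i), $\|\cK(t)\|\lesssim e^{-\vt r_0t}$. Since $\widehat\cK(\lambda)\to0$ at infinity, invertibility persists for $\operatorname{Re}\lambda\geqslant-\gamma$ with $\gamma$ small. We apply the theorem to $e^{\gamma t}\cK$.

In case (ii), let $\mathcal U=\delta_0+\cG$. Multiplication by $t$ is a derivation of the convolution algebra, so $t\cG=\mathcal U*(t\cK)*\mathcal U$. Thus $t^{n+1}\cG$ is a finite sum of convolutions of factors $\mathcal U$ and $t^{i}\cK$, in which the exponents $i$ add up to $n+1$. At most one exponent exceeds $n-1$. We put the factor with the largest exponent in $L^\infty$ and the others in $L^1$. As $\cG=\cK*\mathcal U$ is also bounded, the pointwise estimate follows.

It gives $\|\cG*E(t)\|\lesssim[E]\la t\ra^{-n}$. For $n=2$ and $s<t$, write
$$
\cG*E(t)-\cG*E(s)=\int_0^s\cG(\tau)\big(E(t-\tau)-E(s-\tau)\big)\dd\tau+\int_s^t\cG(\tau)E(t-\tau)\,\dd\tau .
$$
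The two terms are bounded by $C[E](t-s)^\kappa\la s\ra^{-2-\kappa}$ and $C[E]\la s\ra^{-3}\min(1,t-s)$.
\end{proof}

\subsection{Proof of Proposition~\ref{penrose}}
We may assume $\mu\neq0$. Suppose that $\varsigma=\widehat\cK(\lambda)\varsigma$ with $\operatorname{Re}\lambda\geqslant0$ and $\varsigma\neq0$. Then $V=\K\varsigma\in H^{3/2}$ is nonzero and has zero mean. For the Hermitian product,
\begin{equation}\label{positive}
\big(\widehat{\mathcal R}(\lambda)V,V\big)=(\varsigma,\K\varsigma)\in[0,\infty).
\end{equation}
The correlation $\Gamma(\tau)=(V\circ\varphi_{-\tau},V)_{L^2(M_1)}$ is positive definite. It is even by time reversal, and it decays exponentially by \eqref{mixing}. So $\Gamma(\tau)=\int e^{i\omega\tau}d(\omega)\,\dd\omega$, where $d\geqslant0$ is even, real analytic and not identically zero. We have $(\mathcal R(t)V,V)=G'(t)$, with
$$
\begin{gathered}
G(t)=\int_0^\infty|\mu'(r^2/2)|\,\Gamma(rt)\,r^{n-1}\dd r=\int e^{i\omega t}\tilde d(\omega)\,\dd\omega,\\
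\tilde d(\omega)=\int_0^\infty|\mu'(r^2/2)|\,d(\omega/r)\,r^{n-2}\dd r .
\end{gathered}
$$
Since $d$ has isolated zeros, $\tilde d(\omega)>0$ for all $\omega\neq0$. The left side of \eqref{positive} equals $\lambda\widehat G(\lambda)-G(0)$, and we distinguish three cases.

If $\operatorname{Re}\lambda>0$, it equals $-\int\frac{\omega^2}{\lambda^2+\omega^2}\tilde d(\omega)\,\dd\omega$, which is negative for real $\lambda$ and not real otherwise. If $\lambda=0$, it equals $-G(0)<0$. If $\lambda=i\omega\neq0$, its imaginary part is $\pi\omega\tilde d(\omega)\neq0$. Each case contradicts \eqref{positive}.\qed

\section{Singular interactions}\label{s:A}

We prove Theorem~\ref{thmA}. In \S\ref{ss:bootA} we reduce the decay of $\sigma$ to a high-order estimate and a low-order estimate, which are proved in \S\ref{ss:high} and \S\ref{ss:low}. Constants may depend on $\K,\mu,r_0$.

\subsection{The bootstrap argument}\label{ss:bootA}
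We first recall the local theory. For compactly supported solutions and large $s$, the usual energy estimate reads
$$
\frac{\dd}{\dd t}\|u\|_{H^s}\lesssim(1+\|\Phi\|_{\Cs^2})\|u\|_{H^s}+\|\Phi\|_{H^{s+1}}\|\nabla u\|_{L^\infty}.
$$
The support and $\|\nabla u\|_{L^\infty}$ are controlled by $\|\Phi\|_{\Cs^2}$. So smooth data give smooth solutions, which persist as long as $\|\Phi\|_{\Cs^2}$ stays bounded. The $L^2$ estimate for differences gives uniqueness and stability. It is thus enough to treat smooth $g_0$, with constants depending only on $\|g_0\|_{\Cs^N}$. The general case follows by mollification, replacing $r_0$ by $r_0/2$.

Set $\theta=\kappa/4$, and fix an even integer $N\geqslant2(k+\ell)/\theta$. Let $\vt_1=\vt r_0/8$, and let $\gamma\leqslant\vt_1/2$ be as in Lemma~\ref{resolvent}(i). If $\mu=0$, then $\cG=0$ and we take $\gamma=\vt_1/2$.

\begin{lemm}\label{high}
There are $\delta,p,C_*>0$, independent of $T$, such that the following holds. If $\eps\leqslant1$ and $\|\Phi(t)\|_{\Cs^{N/2+2}}\leqslant\delta\la t\ra^{-2}$ on $[0,T]$, then $\|\sigma(t)\|_{H^N}\leqslant C_*\la t\ra^p$ on $[0,T]$.
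\end{lemm}

For $\eps\leqslant\eps_1\ll1$, we make the bootstrap assumptions
\begin{equation}\label{bootA}
\|\sigma(t)\|_{H^{-1/2}}\leqslant\eps_1e^{-\gamma t},\qquad\|\sigma(t)\|_{H^N}\leqslant2C_*\la t\ra^p\qquad\text{on }[0,T].
\end{equation}

\begin{lemm}\label{low}
There are $c,C>0$ such that \eqref{bootA} implies
$\|E(t)\|_{H^{-1/2}}\leqslant C(\eps+\eps_1^{1+c})e^{-\gamma t}$ on $[0,T]$.
\end{lemm}

By \eqref{K}, interpolation and Sobolev embedding, \eqref{bootA} implies
\begin{equation}\label{interp}
\|\Phi(t)\|_{\Cs^{N/2+2}}\lesssim(\eps_1e^{-\gamma t})^{1/4}\la t\ra^p,\qquad\|\Phi(t)\|\lesssim(\eps_1e^{-\gamma t})^{1-\theta}.
\end{equation}
For $\eps_1$ small, Lemma~\ref{high} therefore improves the second bound in \eqref{bootA} by a factor $2$. Lemmas~\ref{low} and~\ref{resolvent} improve the first one by a factor $2$ if $\eps_1=C'\eps$, with $C'$ large and $\eps$ small. By continuity, the solution is global and \eqref{bootA} holds for all times.

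\subsection{Proof of Lemma~\ref{high}}\label{ss:high}
We differentiate along a distribution of $n$-planes which is transported by the flow. This is in the spirit of the change of variables of Bardos and Degond \cite{BD}. Averaging is then used at top order, as in \cite{HR}.

We work with tensors on $\Sigma$ depending on $(t,\xi)$. Let $\nabla^h,\nabla^v$ be the horizontal and vertical covariant derivatives. Let $\cD=\partial_t+\xi\cdot\nabla^h-\nabla\Phi\cdot\nabla^v$ be the covariant derivative along trajectories. Let $\Omega_t$ be the image of $\{r_0/4<r<4/r_0\}$ under the flow from time $0$ to time $t$. Speeds change by $O(\delta)$. Hence $g(t)$ is supported in $\{r_0/2\leqslant r\leqslant2/r_0\}$, and $\Omega_t$ contains the support of a fixed radial cutoff $\chi$ equal to $1$ on that set. In particular $\sigma-\pi_*(\chi u)$ is constant on $\Sigma$.

\smallskip
\emph{Step 1: the Riccati equation.} Let $\Pi_\xi$ be the orthogonal projection onto $\xi^\perp$. The tensor $U_*=(U^s+U^u)/2$ satisfies
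$$
XU_*+U_*^2+R_\xi=-\tfrac14(U^u-U^s)^2,
$$
and $U^u-U^s$ is invertible on $\xi^\perp$. Regularizing in flow boxes, we approximate $U_*$ and $XU_*$ uniformly. We obtain a smooth symmetric $U=\Pi_\xi U\Pi_\xi$ such that $XU+U^2+R_\xi\leqslant-c\,\Pi_\xi$ on $\{r_0/5\leqslant r\leqslant5/r_0\}$, with $c>0$.

Define a symmetric tensor $W$ on $\Omega_t$ by
\begin{equation}\label{riccati}
\cD W+W^2+R_\xi+\nabla^2\Phi=0,\qquad W|_{t=0}=U+\Id .
\end{equation}
Then $B=W-U$ solves
$$
\cD B=-B^2-UB-BU+Q,\qquad Q\geqslant c\,\Pi_\xi-C\|\Phi\|_{\Cs^2}.
$$
Let $y(t)=1/(2t+2t_0)$. Take $t_0$ large, and then $\delta$ so small that $C\|\Phi\|_{\Cs^2}\leqslant y^2/2$. We claim that $B>y$. Otherwise, at the first time when $B-y$ has a unit null vector $e$, we would have
$$
\la\cD(B-y)e,e\ra\geqslant y^2-C\|\Phi\|_{\Cs^2}+(c-C'y)|\Pi_\xi e|^2>0,
$$
which is impossible. Since $\cD W\leqslant C-W^2$, the tensor $W$ is also bounded from above. So it exists on $[0,T]$ and is uniformly bounded.

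If $\cD J=WJ$ along a trajectory, then
$$
\cD\la BJ,J\ra=|BJ|^2+\la QJ,J\ra\geqslant0 .
$$
Hence $y(s)|J(s)|^2\leqslant C|J(t)|^2$ for $s\leqslant t$. For a covariant tensor $S$, let $W\cdot S$ denote the sum of the actions of $W$ on each slot. Evaluating $S$ on such fields $J$, we find that, along each trajectory,
\begin{equation}\label{tensor}
\cD S+W\cdot S=P\quad\Longrightarrow\quad|S(t)|\leqslant C\la t\ra^{C}\Big(|S(0)|+\int_0^t|P(s)|\,\dd s\Big).
\end{equation}
Here $C$ depends on the rank of $S$.

\smallskip
\emph{Step 2: differentiating along the graph of $W$.} In an orthonormal frame, with summation over repeated indices, set
$$
Z_i=\nabla^h_i+W_{ij}\nabla^v_j,\qquad b_i=\nabla^v_jW_{ij}.
$$
We have $Z\xi=W$, and $Z$ acts as $\nabla$ on tensors independent of $\xi$. Integration by parts in $\xi$ gives $\nabla\pi_*S=\pi_*(ZS+b\otimes S)$. Therefore
\begin{equation}\label{fN}
\nabla^N\sigma=\pi_*f,\qquad f=(Z+b)^N(\chi u).
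\end{equation}
Let $\star$ denote contractions of tensors. By \eqref{riccati} and the identity $[\nabla^v_j,\cD]=\nabla^h_j$,
\begin{equation}\label{commute}
\cD Z_iS=Z_i\cD S-W_{ij}Z_jS+R\star\xi\star S,\qquad\cD b_i+W_{ij}b_j=-Z_jW_{ij}+R\star\xi .
\end{equation}
The second identity is obtained by applying $\nabla^v_j$ to the $(i,j)$ entry of \eqref{riccati}.

We assign the order $j$ to $\nabla^{j+2}\Phi$, $Z^jW$, $Z^{j-1}b$ and $Z^ju$. The operator $Z$ raises the order by at most one. By \eqref{riccati}, \eqref{commute} and $\cD u=0$, each of the tensors $Z^jW$, $Z^{j-1}b$, $Z^ju$ with $j\geqslant1$ solves an equation $\cD S+W\cdot S=P$. Here $P$ is a polynomial in the above quantities, of total order at most $j$, whose coefficients are smooth functions of $(x,\xi)$.

The system is triangular. The only factors of order exactly $j$ in $P$ are $\nabla^{j+2}\Phi$, in the equation for $Z^jW$, and $Z^jW$, in the equation for $Z^{j-1}b$. By \eqref{tensor} and induction, all quantities of order $j\leqslant N/2$ are $O(\la t\ra^C)$ in $L^\infty(\Omega_t)$.

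For $j\leqslant N$, each monomial has at most one factor of order greater than $N/2$. We estimate this factor in $L^2(\Omega_t)$, using that the flow preserves the volume and that $\|\Phi\|_{H^{N+2}}\lesssim\|\sigma\|_{H^N}$. A second induction bounds $Z^jW$, $Z^{j-1}b$ and $Z^ju$ in $L^2(\Omega_t)$ by $C\la t\ra^C(1+\mathcal E(t))$, where $\mathcal E(t)=\|\sigma\|_{L^2(0,t;H^N)}$. Since $f$ is a polynomial of total order at most $N$, we obtain
\begin{equation}\label{fbound}
\sup_{s\leqslant t}\|f(s)\|_{L^2}+\|\cD f\|_{L^2((0,t)\times M)}\leqslant C\la t\ra^C(1+\mathcal E(t)).
\end{equation}

\smallskip
\emph{Step 3: averaging.} We use the lemma of DiPerna and Lions \cite{DL}: if $f,f_0,f_1\in L^2(\R\times\R^n\times\R^n)$ and $\partial_tf+v\cdot\nabla_xf=f_0+\operatorname{div}_vf_1$, then $\int f\rho(v)\,\dd v\in H^{1/4}(\R\times\R^n)$ for $\rho\in\Cs^\infty_c$, with the corresponding linear bound.

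In local coordinates $(x,v)$ on the tangent bundle, $\cD=\partial_t+v\cdot\nabla_x+a\cdot\nabla_v$ up to terms of order zero. Both $a$ and $\nabla_va$ are bounded on the support of $f$. We localize $f$ in $x$, extend it outside $[0,t]$ by flat free transport, and cut off in time. Then \eqref{fN} and \eqref{fbound} give
$$
\|\sigma\|_{L^2(0,t;H^{N+1/4})}\leqslant C\la t\ra^C(1+\mathcal E(t)).
$$
Now $\|\sigma(t)\|_{L^2}$ is bounded, because $\|u\|_{L^\infty}$ is. By interpolation,
$$
\mathcal E(t)\leqslant C\la t\ra^C(1+\mathcal E(t))^{4N/(4N+1)}.
$$
Since $\mathcal E(t)$ is finite, it is bounded by a polynomial in $t$. By \eqref{fN} and \eqref{fbound}, so is $\|\sigma(t)\|_{H^N}$.\qed

\subsection{Proof of Lemma~\ref{low}}\label{ss:low}
Fix a nonincreasing smooth function $\chi$, equal to $1$ on $[0,1]$ and supported in $[0,2)$. For $j\in\mathbb Z$, put
\begin{equation}\label{dyadic}
r_j=2^{-j},\qquad\chi_j=\chi(r/r_j),\qquad\beta_j=\chi_{j-1}-\chi_j .
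\end{equation}
Write $g=\sum_jg_j$, where $g_j$ solves \eqref{g} with datum $\beta_jg_0$ and source $\beta_jF$. Only finitely many $g_j$ are nonzero, and for these $r_j\geqslant r_0/4$. By \eqref{interp}, speeds change very little, so $g_j$ remains supported in $D_{r_j}\cS_0$.

After the scaling \eqref{scaling} with $a=r_j$, Section~\ref{s:shell} applies to each $g_j$. In the original time variable, all the exponential rates there are at least $\vt_1$. By \eqref{interp} we can take
$$
\cN=C\eps_1^{1-\theta},\qquad\mathfrak e(t)\lesssim e^{-(1-\theta)\gamma t}.
$$
We combine \eqref{meanH1} with \eqref{wide}, choosing $\eta$ so that $\eta r_j\leqslant\gamma/2$. As $\theta\leqslant1/8$, this gives
\begin{equation}\label{meanA}
\|\partial_t\bar g_j(t)\|_{H^1}\lesssim\eps_1^{2-2\theta}e^{-\gamma t/3},\qquad\|\bar g_j(t)\|_{H^1}\lesssim\eps_1 .
\end{equation}

Fix $t$, and let $\psi$ have zero mean, with $\|\psi\|_{H^{1/2}}\leqslant1$. Split $\psi=\psi^<+\psi^>$ with the spectral projector of $\sqrt{-\Delta}$ at the frequency
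$$
\lambda=(\eps_1e^{-\gamma t})^{-\theta/\ell}.
$$
For the high frequencies, \eqref{bootA} and \eqref{Rbound} give
$$
\begin{aligned}
\Big|\int_\Sigma E(t)\psi^>\Big|&\leqslant\lambda^{-N}\|\sigma(t)\|_{H^N}+\lambda^{-1/4}\|\cK*\sigma(t)\|_{H^{-1/4}}\\
&\lesssim\big(\eps_1^2+\eps_1^{1+\theta/(4\ell)}\big)e^{-\gamma t}.
\end{aligned}
$$
Next, $\int_\Sigma E(t)\psi^<$ is the sum over $j$ of the quantities \eqref{duhamel} for $g_j$, with $\phi=\psi^<$. We estimate the three terms appearing in Lemma~\ref{super}.

By \eqref{mixing}, the initial term is $O(\eps e^{-\gamma t})$. By the first formula in \eqref{cV} and \eqref{mixing},
$$
|I(t)|\lesssim\int_0^te^{-\vt_1(t-s)}\|\bar g_j(s)\|_{H^1}\|\Phi(s)\|_{H^{3/2}}\,\dd s\lesssim\eps_1^2e^{-\gamma t}.
$$
No derivative is lost in this estimate. Finally $\|\psi^<\|_{\Cs^{m+1}}\lesssim\lambda^\ell$, so the remainder is at most
$$
C(\eps_1e^{-\gamma t})^{-\theta}\,\eps_1^{2-2\theta}\,e^{-(1-\theta)(1+\kappa)\gamma t}\leqslant C\eps_1^{3/2}e^{-\gamma t}.
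$$
Here we used $(1-\theta)(1+\kappa)-\theta\geqslant1$ and $\theta\leqslant1/8$. Since $E(t)$ has zero mean, the lemma follows.\qed

\subsection{End of the proof of Theorem~\ref{thmA}}
We now have \eqref{bootA} for all times, with $\eps_1=C'\eps$. Interpolation gives $\|\sigma(t)\|_{H^{N/2}}\lesssim(\eps e^{-\gamma t})^{1/3}$. By \eqref{meanA}, $\bar g(t)$ converges in $H^1$, with error $O(\eps e^{-\gamma t/3})$, to a function of size $O(\eps)$. We write this function as $(h_\infty-\mu)(\Ham)$.

For centered $\phi$ with $\|\phi\|_{\Cs^m}\leqslant1$, we use \eqref{crude} and estimate the source term by \eqref{mixing}. This gives
$$
|\la g(t),\phi\ra|\lesssim\eps e^{-\vt_1t}+\int_0^te^{-\vt_1(t-s)}\big(\|\Phi(s)\|_{H^{3/2}}+\cN\|\Phi(s)\|\big)\dd s\lesssim\eps e^{-\gamma t/3}.
$$
The theorem follows, with $\gamma/3$ in place of $\gamma$.\qed

\section{Slow particles}\label{s:B}

We prove Theorem~\ref{thmB}. After setting up the bootstrap, we decompose the solution according to the time at which particles enter the hyperbolic regime. We then show that each piece is regular at its entry time, and we sum the contributions.

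\subsection{The bootstrap argument}
Since the kernel is smooth, all the derivatives of $\Phi$ are bounded in terms of $\|u\|_{L^1}$, which is conserved. Over a short time $t_0$, a trajectory of speed $r$ is a Lipschitz function of the potential, with constant $O(t_0(1+r)^Ce^{Crt_0})$. This is integrable against $e^{-r}$. The contraction principle thus gives local existence and uniqueness. As $\sup e^r|u|$ grows at most exponentially, the solution is global. Moreover $\sigma$ is $\Cs^1$ in time with values in $H^{-\ell}$.

We use the norm \eqref{bracket} on $[0,T]$, with values in $H^{-\ell}$ for $\sigma$ and $E$, and in $\Cs^k$ for potentials. Thus $[\Phi]\lesssim[\sigma]$.

\begin{lemm}\label{mainB}
There is $C>0$ with the following property. For every integer $J\geqslant1$ there is $C_J$ such that, if $\eps\leqslant\eps_1\leqslant1/C_J$ and $[\sigma]\leqslant\eps_1$, then
$$
[E]\leqslant C_J(\eps+\eps_1^2)+C2^{-J}\eps_1 .
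$$
The constants do not depend on $T$.
\end{lemm}

By Lemma~\ref{resolvent}, $[\sigma]\leqslant C[E]$. We choose $J$ large, then $\eps_1=C'\eps$ with $C'$ large, and finally $\eps$ small. Then $[\sigma]\leqslant\eps_1$ implies $[\sigma]\leqslant\eps_1/2$. By continuity in $T$, we get $[\sigma]\leqslant C'\eps$ on $\R_+$.

In the proof of the lemma, implicit constants are independent of $J$, and we set
$$
\nu=\eps+2^{-J}\eps_1 .
$$

\subsection{Decomposition of the solution}
We keep the notation \eqref{dyadic}. Define the \emph{entry times}
$$
t_j=0\quad(j\leqslant J),\qquad t_j=1/r_j\quad(j>J).
$$
Let $G_j$ be the solution on $[t_j,T]$ of
$$
\partial_tG_j+(X+Y_\Phi)G_j=\chi_jF,\qquad G_j(t_j)=\begin{cases}\chi_jg_0&\text{if }j\leqslant J,\\ \chi_jG_{j-1}(t_j)&\text{if }j>J.\end{cases}
$$
Put $g_j=G_{j-1}-G_j$ on $[t_j,T]$. It solves the same equation with source $\beta_jF$, and
\begin{equation}\label{decomp}
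g=\sum_{j\leqslant i}g_j+G_i\quad\text{on }[t_i,T].
\end{equation}
After time $t_j$, speeds change by at most $C\eps_1\la t_j\ra^{1-n}$. This is at most $r_j/10$ if $C_J$ is large. So $G_j$ is supported in $\{r\leqslant2.1\,r_j\}$, and $g_j$ in $D_{r_j}\cS_0$.

The source vanishes on the null section. More precisely, for $j\geqslant J$,
\begin{equation}\label{Fsmall}
\|(\chi_jF(t))\circ D_{r_j}\|_{\Cs^m}\lesssim r_j\eps_1\la t\ra^{-n}.
\end{equation}
Integrating along trajectories, we deduce that
\begin{equation}\label{Gsup}
\|G_j(t)\|_{L^\infty}\lesssim\nu\qquad(j\geqslant J).
\end{equation}

Let $w_j$, $V_j$ and $F_j$ be the solution, potential and source obtained from $g_j$ by the scaling \eqref{scaling}, with $a=r_j$ and $t_*=t_j$. For $j>J$,
\begin{equation}\label{Vslow}
[V_j]\lesssim\eps_1r_j^{n-2},\qquad\|F_j(t)\|_{\Cs^m}\lesssim\nu\la t\ra^{-n}.
\end{equation}
For $j\leqslant J$, we have $\|V_j(t)\|\lesssim4^J\eps_1$ and
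\begin{equation}\label{Vfast}
\begin{gathered}
[V_j]\leqslant C_J\eps_1(1+r_j)^n,\qquad\|w_j(0)\|_{\Cs^m}\leqslant C_J\eps e^{-r_j/2},\\
\|F_j(t)\|_{\Cs^m}\leqslant C_J\eps_1e^{-r_j/2}\la t\ra^{-n}.
\end{gathered}
\end{equation}
After enlarging $C_J$, Section~\ref{s:shell} applies to every $w_j$.

\subsection{Regularity at the entry times}

\begin{lemm}\label{entry}
For $j>J$, we have $\|w_j(0)\|_{\Ain}\lesssim\nu$.
\end{lemm}

\begin{proof}
Consider the profiles $P_j=G_{j-1}(t_j)\circ D_{r_j}\circ\varphi_1$, for $j>J$. They are supported in $\{r\leqslant4.2\}$, and $\|P_j\|_{L^2}\lesssim\nu$ by \eqref{Gsup}. Rescaled by $r_J$, the interval $[0,t_{J+1}]$ has length $2$ and the potential is small. Hence \eqref{Fsmall} gives $\|P_{J+1}\|_{\Cs^m}\lesssim\nu$.

Solving the equation for $G_j$ between $t_j$ and $t_{j+1}$, we get
$$
P_{j+1}=(\chi P_j)\circ f_j+S_j,\qquad f_j=\varphi_{-1}\circ\Psi_j\circ D_{1/2}\circ\varphi_1,\qquad\|S_j\|_{\Cs^m}\lesssim\nu .
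$$
Here $\Psi_j$ is the flow of $X+Y_{V_j}$ from time $1$ to time $0$. If $V_j=0$, then $f_j=\varphi_{-2}D_{1/2}\varphi_1=D_{1/2}$. By \eqref{Vslow}, $f_j$ is therefore $O(\eps_1)$-close to $D_{1/2}$ in $\Cs^{k-1}$ on compact sets.

By \eqref{alpha}, there is $c>0$ such that $|\zeta_v|\geqslant c|\zeta_h|$ on $\cC^s(4C_0^2\alpha)$ over $\cS'$. Let $A$ be a cutoff operator equal to $1$ on $\{|\zeta_v|\geqslant c|\zeta_h|\}$ over $\{r\leqslant6\}$, with $\WF(A)\subset\{|\zeta_v|\geqslant\frac23c|\zeta_h|\}$. We use the metric $|\zeta|^2=|\zeta_v|^2+\frac{c^2}4|\zeta_h|^2$.

The lift of $D_{1/2}$ is $(\zeta_h,\zeta_v)\mapsto(\zeta_h,2\zeta_v)$. Over $\{r\leqslant5\}$, it maps $\WF(A)$ into the cone where $A=1$, and it expands the norm there by a factor at least $3/2$. Moreover $\det\dd D_{1/2}=2^{-n}$, and $(3/2)^{2n}2^{-n/2}>2$ because $n\geqslant2$. Lemma~\ref{comp} thus applies with $\Theta=1/2$ and $a=\chi\circ f_j$. It gives
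$$
\|AP_{j+1}\|_{H^m}\leqslant\tfrac12\|AP_j\|_{H^m}+C\nu .
$$
Hence $\|P_j\|_A\lesssim\nu$ for all $j>J$.

Finally $w_j(0)=(1-\chi)\,P_j\circ\varphi_{-1}$. Over $\cS'$, the lift $\tilde\varphi_{-1}$ maps $\WF(\Ain)$ into $\cC^s(4C_0^2\alpha)$, where $A=1$. One more application of Lemma~\ref{comp} concludes the proof.
\end{proof}

\subsection{Proof of Lemma~\ref{mainB}}
Let $\psi$ have zero mean, with $\|\psi\|_{H^\ell}\leqslant1$, so that $\|\psi\|_{\Cs^{m+2}}\lesssim1$. For $i\geqslant J$ and $t\geqslant t_i$, \eqref{decomp} gives
\begin{equation}\label{Edecomp}
\int_\Sigma E(t)\psi=\sum_{j\leqslant J}q_j(t)+\sum_{J<j\leqslant i}\big(q_j(t)-l_j(t)\big)+p_i(t),
\end{equation}
where
\begin{align*}
q_j(t)&=\la g_j(t),\psi\ra-\int_{t_j}^t\la\beta_jF(s),\psi_{t-s}\ra\,\dd s,\\
l_j(t)&=\int_0^{t_j}\la\beta_jF(s),\psi_{t-s}\ra\,\dd s,\\
p_i(t)&=\la G_i(t),\psi\ra-\int_0^t\la\chi_iF(s),\psi_{t-s}\ra\,\dd s .
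\end{align*}
Since $Y_\Phi\psi=0$, the time derivatives of these functions are given by the same formulas with $X\psi$ in place of $\psi$. Note that $(X\psi)\circ D_{r_j}=r_jX\psi$.

\smallskip
\emph{The indices $j\leqslant J$.} By \eqref{Vfast} and \eqref{crude},
$$
\sum_{j\leqslant J}|q_j(t)|\leqslant C_J(\eps+\eps_1^2)\la t\ra^{-n}.
$$
For $n=2$, Proposition~\ref{dim2} gives $\sum_{j\leqslant J}(|q_j|+|q_j'|)\leqslant C_J(\eps+\eps_1^2)\la t\ra^{-2-\kappa}$. In all dimensions, the first sum in \eqref{Edecomp} thus has norm \eqref{bracket} at most $C_J(\eps+\eps_1^2)$.

\smallskip
\emph{The indices $j>J$.} By \eqref{mixing} and \eqref{Fsmall}, for $t\geqslant t_j$,
$$
|l_j|+r_j^{-1}|l_j'|\lesssim\nu r_j^ne^{-\vt r_jt}.
$$
By Lemma~\ref{entry} and \eqref{Vslow}, we can take $\cN=C\nu$ for $w_j$. The rescaled time is $r_jt-1$. Estimate \eqref{crude} and Proposition~\ref{dim2} give
\begin{align}
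|q_j|&\lesssim\nu\big(r_j^ne^{-\vt r_jt}+r_j^{n-2}t^{-n}\big)&&\text{if }n\geqslant3,\label{q3}\\
|q_j|+r_j^{-1}|q_j'|&\lesssim\nu\,t^{-2}(r_jt)^{-\kappa}&&\text{if }n=2.\label{q2}
\end{align}
The functions $l_j$ satisfy these bounds as well. Finally, \eqref{Fsmall} and \eqref{Gsup} give
\begin{equation}\label{pi}
|p_i|+r_i^{-1}|p_i'|\lesssim\nu r_i^n .
\end{equation}

Given $t$, choose $i\geqslant J$ with $t_i\leqslant t<t_{i+1}$. Then $r_i\lesssim\la t\ra^{-1}$, and $r_jt\geqslant1$ for $J<j\leqslant i$. Summing \eqref{q3} or \eqref{q2} and adding \eqref{pi}, we find that the last two terms of \eqref{Edecomp} are $O(\nu\la t\ra^{-n})$.

It remains to bound their increments when $n=2$ and $0<t-s\leqslant\la s\ra$. Choose $i$ with $t_i\leqslant s<t_{i+1}$, and use \eqref{Edecomp} with this same $i$ at both times. By \eqref{q2} and \eqref{pi}, the increment is at most
$$
C\nu\la s\ra^{-2-\kappa}\sum_{j\in\mathbb Z}r_j^{-\kappa}\min\big(1,r_j(t-s)\big)+C\nu\la s\ra^{-3}(t-s)\lesssim\nu\la s\ra^{-2-\kappa}(t-s)^\kappa .
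$$
Taking the supremum over $\psi$ proves the lemma.\qed

\subsection{End of the proof of Theorem~\ref{thmB}}
The integer $J$ is now fixed, and $[\sigma]\lesssim\eps$ on $\R_+$. It remains to prove weak convergence.

Let $\phi^1$ be a centered function, of class $\Cs^{m+1}$ on $[0,\infty)\times M_1$, which vanishes for $r=0$. For $j\geqslant0$, the norm of $\phi^1\circ D_{r_j}$ in $\Cs^m(\cS)$ is $O(r_j)$. By \eqref{crude} and \eqref{mixing}, $g_j$ then contributes $O(\eps r_j^{n+1}\la r_jt\ra^{-n})$ to $\la g(t),\phi^1\ra$. This is summable over $j\geqslant 0$ in every dimension. We use \eqref{Vfast} for $j<0$ and \eqref{Gsup} for $G_i$, and obtain
\begin{equation}\label{phi1}
|\la g(t),\phi^1\ra|\lesssim\eps\la t\ra^{-n}\|\phi^1\|_{\Cs^{m+1}([0,\infty)\times M_1)}.
\end{equation}

Now let $\|\phi\|_{\Cs^\ell}\leqslant1$ and write
$$
\phi=\bar\phi+\psi+\phi^1,\qquad\psi=\phi|_{\xi=0}-\bar\phi(0).
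$$
The contribution of $\psi$ is controlled by $\|\sigma(t)\|_{H^{-\ell}}$, and that of $\phi^1$ by \eqref{phi1}. Since $\bar\phi'(0)=0$, estimate \eqref{phi1} also applies to $Y_\Phi\bar\phi=-\bar\phi'(r)X_1\Phi$. Therefore
$$
\Big|\frac{\dd}{\dd t}\la g(t),\bar\phi\ra\Big|=|\la g(t),Y_\Phi\bar\phi\ra|\lesssim\eps^2\la t\ra^{-2n}.
$$
We also have $\|g(t)\|_{L^\infty}\leqslant\eps+\int_0^\infty\|F\|_{L^\infty}\lesssim\eps$. Hence $\bar g(t)$ has a weak-$*$ limit of size $O(\eps)$, which we write as $(h_\infty-\mu)(\Ham)$. Tested against $\bar\phi$, it is reached at the rate $\eps^2\la t\ra^{1-2n}\leqslant\eps^2\la t\ra^{-n}$. This completes the proof.\qed

\end{document}
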